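\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{problemX}{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Lef}{\mathbb{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{\mathsf{S}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\codim}{\operatorname{codim}}
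\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title[Symmetrizers and Bernstein--Sato multiplicities]{Quantum symmetrizers and the multiplicities of Bernstein--Sato roots of hyperplane arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the strong monodromy conjecture with multiplicities for all hyperplane arrangements: the order of a pole of the topological or motivic zeta function is at most the multiplicity of the corresponding root of the Bernstein--Sato polynomial. We also determine the Bernstein--Sato polynomial of every complex reflection arrangement. For the Vandermonde determinant this is a formula conjectured by Bapat and Walters.

The proof measures how far a geometric version of the quantum symmetrizer degenerates along a face of the region where generalized Selberg integrals converge. For Coxeter groups we find the exact denominator of the inverse of the quantum symmetrizer itself, a question that goes back to Zagier.
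\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background}
The \emph{Bernstein--Sato polynomial} of $f\in\C[z_1,\ldots,z_n]$ is the monic polynomial $b_f(s)$ of least degree such that
$$b_f(s)\,f^s=Q(s)\,f^{s+1}$$
for some differential operator $Q(s)$, polynomial in $z$ and $s$. Its roots are negative rational numbers \cite{Ka76}. We write $\mu_f(\alpha)$ for the multiplicity of the root $-\alpha$.

A second invariant comes from a log resolution of $f$. Let $E_i$ be its divisors, $m_i$ the order of $f$ along $E_i$, and $r_i-1$ the order of the Jacobian. With $E_I^\circ$ the open strata, the \emph{topological zeta function} \cite{DL92} is
$$Z^{\rm top}_f(s)=\sum_I\chi(E_I^\circ)\prod_{i\in I}\frac1{m_is+r_i}.$$
It is a specialization of the motivic zeta function \cite{DL98}. The strong monodromy conjecture of Igusa, Denef and Loeser predicts that its poles are roots of $b_f$. The sharp form of the conjecture also accounts for their orders.

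\begin{problemX}[Strong monodromy conjecture with multiplicities]
Show that $b_f(s)Z_f^{\rm top}(s)$ is a polynomial.
\end{problemX}

In this article $f$ is a product of linear forms. Multiplicities of roots are then hard to find even in the most symmetric example.

\begin{problemX}[Conjecture of Bapat and Walters \cite{BW15}]
Let $b_n$ be the Bernstein--Sato polynomial of $\prod_{1\le i<j\le n}(z_i-z_j)$, with $b_1=1$. Show that for $n\geq2$
\begin{equation}\label{eq:BW}
b_n(s)=\lcm_{\lambda\vdash n,\ \lambda\neq(n)}\big(b_{\lambda_1}b_{\lambda_2}\cdots\big)\cdot\prod_{j=n-1}^{(n-1)^2}\Big(s+\frac{j}{\binom n2}\Big).
\end{equation}
\end{problemX}

We review what is known. Budur, Musta\c t\u a and Teitler \cite{BMT11} reduced the statement about the location of the poles to their $n/d$-conjecture. That conjecture was proved for reduced arrangements of rank three \cite{BSY11}, for tame arrangements \cite{Wa17} and for Weyl arrangements \cite{BW17}, and recently in general by Davis and Yang \cite{DY26}. For free arrangements the set of roots of $b_f$ is known by work of Maisonobe and Bath \cite{Ma16,Ba20}. Saito \cite{Sa16} found the multiplicity of the root $-1$ for reduced arrangements and gave upper bounds for the others. To our knowledge none of these works gives the lower bounds on multiplicities that the two problems require.

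\subsection{Main Results}
A related mechanism appears in Lentner's study of screening operators \cite{Le17}. He writes integrals of $\prod z_i^{m_i}\prod(z_i-z_j)^{m_{ij}}$ over a torus as the quantum symmetrizer applied to integrals over a simplex. The latter converge if the exponents are \emph{subpolar}, that is, if $\sum_{i<j\in J}\mathrm{Re}\,m_{ij}>1-|J|$ for all $J$ with $|J|\ge2$. On the boundary of this region a pole can cancel a zero of the symmetrizer and leave a nonzero value.

In our setting, if a $k$-fold residue survives, then the symmetrizer must degenerate to order $k$, and the Bernstein--Sato polynomial must vanish to that order.

Let $\A$ be a central arrangement and $f=\prod_{H\in\A}\ell_H^{a_H}$ with integers $a_H\ge1$. The role of the subpolar region is played by the independence polytope $P\subset\R^\A$ of the matroid of $\A$. A face of $P$ is \emph{positive} if it contains a point with all coordinates positive.

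\begin{maintheorem}\label{thm:main}
Let $F$ be a positive face of $P$ and let $0<\alpha\le1$. If $\alpha a-\nu$ lies in the affine span of $F$ for some $\nu\in\N_0^\A$, then
$$\mu_f(\alpha)\ \ge\ \codim F.$$
\end{maintheorem}

The point $\alpha a-\nu$ may lie far outside $P$, where the integrals diverge and positivity gives no information. The theorem solves both problems.

\begin{theorem}\label{thm:zeta}
For every central arrangement, reduced or not, $b_f(s)Z^{\rm top}_f(s)$ is a polynomial. The same bound holds for the orders of the poles of the motivic zeta function, in the sense of Theorem \ref{thm:motivic}.
\end{theorem}

\begin{theorem}\label{thm:reflection}
Let $W$ be a finite complex reflection group and $b_W$ the Bernstein--Sato polynomial of its reduced reflection arrangement. Then $b_W$ is the product of the polynomials of the irreducible factors of $W$. If $W$ is irreducible of rank $r$ with $m$ reflecting hyperplanes, then
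$$b_W(s)=\lcm_{W'}\big(b_{W'}(s)\big)\cdot\prod_{j=r}^{2m-r}\Big(s+\frac jm\Big),$$
where $W'$ runs over the proper parabolic subgroups. In particular \eqref{eq:BW} holds.
\end{theorem}

In Theorem \ref{thm:zagier} we apply the same principle to the quantum symmetrizer $\sum_wq^{\ell(w)}w$ of a Coxeter group and obtain the exact denominator of its inverse. For the symmetric group, Zagier \cite{Za92} conjectured a denominator. Meljanac and Svrtan \cite{MS96} found a counterexample for $n=8$ and proved a weaker bound.

Two ideas are borrowed. The quantum symmetrizer is the map from compactly supported to ordinary twisted cohomology; see \cite{KS19}, and \cite{BBM16} for a de Rham version on arbitrary arrangements. Comparing a given exponent with a unitary one on the same wall, by means of the Hodge filtration, is inspired by \cite{DY26}. We carry out this comparison on faces of any codimension and for iterated residues. No result of these three papers is used in the proofs.

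\subsection{Annotated Table of Content}~

\noindent{\sc 2. Arrangements and Subpolar Weights.} We describe the faces of $P$ by nested sets and fix a compactification.

\smallskip\noindent{\sc 3. The Symmetrizer along a Face.} A face of codimension $k$ gives two lattices $H^-\subset H^+$ in twisted cohomology. The class of the volume form has a pole of order at most $k$ with respect to $H^-$. One component of its leading coefficient is constant along the affine span of the face, and at a unitary point this component is nonzero. This proves the Main Theorem.

\smallskip\noindent{\sc 4. Example: Reflection Groups.} Here the lower bound meets an upper bound. We then treat the quantum symmetrizer directly, using integrals over chambers.

\smallskip\noindent{\sc 5. Application to the Monodromy Conjecture.} We write the zeta function as a sum over the normal cones of $P$. A suitable triangulation removes the poles that the Main Theorem does not account for.

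\section{Arrangements and Subpolar Weights}

\subsection{Dense Flats and Nested Sets}
We may assume that $\A$ is essential in $\C^n$. We identify a flat with the set of hyperplanes containing it, and write $r(T)$ for the rank of $T\subset\A$. For $x\in\C^\A$ put $x(T)=\sum_{H\in T}x_H$. A nonempty flat $X$ is \emph{dense} if its matroid is connected. We set $r_X=r(X)$ and $m_X=a(X)$.

\begin{definition}
A set $\cS$ of dense flats is \emph{nested} if, for any pairwise incomparable $X_1,\ldots,X_p\in\cS$, the union $X_1\cup\cdots\cup X_p$ is a flat with connected components $X_1,\ldots,X_p$.
\end{definition}

No member of a nested set is a union of smaller members. Hence the indicator vectors $1_X$, $X\in\cS$, are linearly independent.

\subsection{The Subpolar Polytope}
\begin{definition}
The \emph{subpolar polytope} of $\A$ is
$$P=\{y\in\R_{\ge0}^\A\mid y(T)\le r(T)\text{ for all }T\subset\A\}.$$
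A subset $T$ is \emph{tight} on a face $F$ if $y(T)=r(T)$ for all $y\in F$.
\end{definition}

By \cite{Ed70}, the vertices of $P$ are the indicator vectors of the independent sets, and it suffices to impose the inequalities for dense flats. For the braid arrangement and $y_{ij}=-m_{ij}$, these inequalities are the closed version of the subpolar condition of \cite{Le17}.

\begin{lemma}\label{lm:face}
Let $F$ be a positive face of codimension $k$.
\begin{enumerate}
\item[a)] The normal cone $\tau_F$ is generated by the $1_X$ with $X$ dense and tight. The equations $y(X)=r_X$ for these $X$ define $\aff F$.
\item[b)] There is a nested set of $k$ tight dense flats.
\item[c)] $F$ contains a point with $y(\A)=n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Claim a) holds because no inequality $y_H\ge0$ is an equality on $F$.

For b), submodularity of $r$ shows that tight sets are closed under union and intersection. So the indicator vectors of a maximal chain of tight sets span those of all tight sets. Tight sets are flats, because $F$ is positive, and their connected components are tight. The components of the members of a chain of flats form a nested set. Its indicator vectors are therefore a basis of the span of $\tau_F$.

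For c), increase the coordinates of a point of $F$ as long as possible within $P$. Tight sets stay tight, and a maximal point has $y(\A)=n$.
\end{proof}

\subsection{The Wonderful Model}\label{sec:model}
Choose a linear form $\ell_0$ that does not vanish identically on any nonzero intersection of hyperplanes of $\A$. Put $\ell_*=1-\ell_0$ and let $U\subset\C^n$ be the affine variety where $f\ell_*\neq0$.

Blow up, in $\mathbb P^n$, the closures of the subspaces belonging to the dense flats, in order of increasing dimension. By \cite{DP95} this gives a smooth projective $Y\supset U$ whose boundary $D$ has simple normal crossings. The components of $D$ are the $E_X$ for dense $X$, the transform $E_*$ of $\{\ell_*=0\}$, and the transform $E_\infty$ of the hyperplane at infinity. The intersection $E_\cS=\bigcap_{X\in\cS}E_X$ is nonempty exactly if $\cS$ is nested.

A \emph{weight} is a vector $x=((x_H),x_*)\in\C^\A\times\C$. It defines
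$$\Phi_x=\ell_*^{-x_*}\prod_H\ell_H^{-x_H},\qquad\nabla_x=d+d\log\Phi_x\wedge.$$
Let $dz=dz_1\wedge\cdots\wedge dz_n$. Compared with a logarithmic volume form, $\Phi_x\,dz$ has order $e_E(x)$ along a component $E$ of $D$, where
$$e_X(x)=r_X-x(X),\qquad e_*(x)=1-x_*,\qquad e_\infty(x)=x(\A)+x_*-n.$$

\section{The Symmetrizer along a Face}

\subsection{Two Lattices of Twisted Forms}
Fix a positive face $F$ of codimension $k\ge1$. Let $\cZ$ be the set of dense flats $X$ for which $e_X$ is constant on $F$. These constants are nonnegative integers, because $P$ has integral vertices. The vectors $1_X$, $X\in\cZ$, lie in the span of $\tau_F$. So at most $k$ of the divisors $E_X$, $X\in\cZ$, pass through any point.

By Lemma \ref{lm:face}c) we can choose a rational point $y$ in the relative interior of $F$ with $y(\A)>n-1$ and with $e_X(y)\notin\Z$ for all $X\notin\cZ$. Complete it to a weight by a rational $y_*$ with $n-y(\A)<y_*<1$. Then $e_*(y)$ and $e_\infty(y)$ lie in $(0,1)$, and all $e_E(y)$ are nonnegative. Define
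$$\Delta^+=\sum_E\big(\lfloor e_E(y)\rfloor-e_E(0)\big)E,\qquad\Delta^-=\Delta^+-\sum_{X\in\cZ}E_X.$$
The residue of $\nabla_x$ on $\cO(\Delta^+)$ along $E$ is $e_E(x)-\lfloor e_E(y)\rfloor$. We call $x$ \emph{admissible} if $(x_H)$ lies in the complex affine span of $F$. For admissible $x$ the residue is $0$ along every $E_X$ with $X\in\cZ$.

The form $\omega=dz$ is a global section of $\Omega^n(\log D)(\Delta^+)$. It vanishes to order $\lfloor e_E(y)\rfloor$ along $E$ and has no other zeroes. By Lemma \ref{lm:face}b),
\begin{equation}\label{eq:res}
\Res_\cS\,\omega\neq0\quad\text{for at least one nested }\cS\subset\cZ\text{ with }|\cS|=k.
\end{equation}

\begin{fact}[{\cite[Theorem 6.2]{EV92}}]
Let $Y\setminus D$ be affine, and let $\mathcal L$ be a line bundle with $\mathcal L^N=\cO(\sum c_EE)$, where $0<c_E<N$ for every component $E$ of $D$. Then $H^q(Y,\Omega^p(\log D)\otimes\mathcal L^{-1})=0$ for $p+q\neq n$.
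\end{fact}

\begin{lemma}\label{lm:vanishing}
We have $H^q(Y,\Omega^p(\log D)(\Delta^\pm))=0$ for $p+q\ne n$.
\end{lemma}
\begin{proof}
Put $y^\pm=y\mp\delta a$ for a small rational $\delta>0$, keeping $y_*$ fixed. The residues $\rho^\pm_E$ of $\nabla_{y^\pm}$ on $\cO(\Delta^\pm)$ all lie in $(0,1)$. Indeed, for $X\in\cZ$ they are $\delta m_X$ and $1-\delta m_X$ respectively. For suitable $N$, the power $\Phi_{y^\pm}^N$ is a rational function with divisor $N(\Delta^\pm+\sum\rho^\pm_EE)$. So the Fact applies to $\mathcal L=\cO(-\Delta^\pm)$.
\end{proof}

Let $\theta=d\log f$. It has residue $m_X>0$ along $E_X$. For admissible $x$, consider the complexes of modules over $R=\C[\hbar,\eps]$
$$K_x^\pm=\big(\Omega^\bullet(\log D)(\Delta^\pm)\otimes R,\ \ \hbar\nabla_x+\eps\,\theta\wedge\big).$$
At $\hbar=1$ they are twisted de Rham complexes for $\Phi_xf^\eps$. Give $\hbar$ and $\eps$ degree $1$, and $p$-forms degree $n-p$. The differential preserves this degree. Let $\mathsf F^p$ be the filtration by forms of degree at least $p$.

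By Lemma \ref{lm:vanishing}, the spectral sequence of $\mathsf F$ degenerates. So $K_x^\pm$ has hypercohomology only in degree $n$, and this is a free graded $R$-module $H_x^\pm$ with
\begin{equation}\label{eq:gr}
\mathrm{gr}^{\,n-q}_{\mathsf F}H_x^\pm=H^q\big(Y,\Omega^{n-q}(\log D)(\Delta^\pm)\big)\otimes R,\qquad\text{generated in degree }q.
\end{equation}
The same argument works over any $R$-algebra, so $H^\pm_x$ commutes with base change.

\begin{definition}
The \emph{symmetrizer} along $F$ is the map $\iota:H_x^-\to H_x^+$ induced by the inclusion $K_x^-\subset K_x^+$.
\end{definition}

\begin{lemma}\label{lm:order}
The map $\iota$ is injective, and its image contains $\eps^kH_x^+$. This remains true after setting $\hbar=0$ or $\hbar=1$.
\end{lemma}
\begin{proof}
Let $I_j$ be the ideal sheaf of the set of points lying on at least $j$ of the divisors $E_X$, $X\in\cZ$. Then $I_1\subset\cdots\subset I_{k+1}=\cO$. These ideals are locally generated by monomials, so the $I_jK_x^+$ are subcomplexes, and $I_1K_x^+=K_x^-$.

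The quotient $I_{j+1}K_x^+/I_jK_x^+$ is a direct sum of complexes, one for each nested $J\subset\cZ$ with $|J|=j$. The terms of this summand are $\cO_{E_J}$-modules. Choose $X\in J$ and a local equation $t$ of $E_X$. Contraction with $t\partial_t$ is a well-defined operator on the summand, independent of the local coordinates. By Cartan's formula its anticommutator with the differential is multiplication by the residue along $E_X$, which is $\hbar\cdot0+\eps m_X$.

Hence $\eps$ kills the hypercohomology of each of the $k$ quotients, and $\eps^k$ kills that of $K_x^+/K_x^-$. Both claims now follow from the long exact sequence, since $H_x^-$ is free. The argument is unchanged for $\hbar=0$ and $\hbar=1$.
\end{proof}

\subsection{The Leading Coefficient}
Define
$$u_x=\iota^{-1}(\eps^k[\omega])\in H_x^-,$$
a homogeneous element of degree $k$. Let $\bar u_x$ be its specialization at $\hbar=1$, $\eps=0$. This is the coefficient of $\eps^{-k}$ in $\iota^{-1}[\omega]$.

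\begin{lemma}\label{lm:transport}
We have $\bar u_x\in\mathsf F^{n-k}$, and its image
$$\gamma\in H^k\big(Y,\Omega^{n-k}(\log D)(\Delta^-)\big)$$
in $\mathrm{gr}_{\mathsf F}^{\,n-k}$ is the same for all admissible $x$.
\end{lemma}
\begin{proof}
Choose a homogeneous basis of $H_x^-$ adapted to \eqref{eq:gr}. An element of degree $k$ involves only basis vectors with $q\le k$, and those with $q=k$ have constant coefficients. Hence $\bar u_x\in\mathsf F^{n-k}$, and $\gamma$ is the reduction of $u_x$ modulo $(\hbar,\eps)$.

Modulo $\hbar$ the complexes $K_x^\pm$ do not depend on $x$. By Lemma \ref{lm:order}, $u_x$ modulo $\hbar$ is the unique preimage of $\eps^k[\omega]$ there. So it does not depend on $x$, and neither does $\gamma$.
\end{proof}

\subsection{The Unitary Point}
We may therefore compute $\gamma$ at $x=y$. Let $L$ be the local system of flat sections of $\nabla_y$. It has finite order, so $L^\vee=\bar L$. Let $j:U\to Y$ be the inclusion.

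The residues of $\nabla_y$ lie in $[0,1)$ on $\cO(\Delta^+)$ and in $(0,1]$ on $\cO(\Delta^-)$. By Deligne's comparison theorem (see \cite[\S2]{EV92}), the two complexes at $\hbar=1$, $\eps=0$ compute $Rj_*L$ and $j_!L$. In particular $\bar u_y\in H^n_c(U,L)$.

Apply the comparison modulo each power of $\eps$. It identifies $\iota$, over $\C[[\eps]]$, with the canonical map
$$H_c^n(U,L_\eps)\to H^n(U,L_\eps),$$
where $L_\eps$ is the local system of free $\C[[\eps]]$-modules defined by $\Phi_yf^\eps$.

Let $\cS\subset\cZ$ be nested with $|\cS|=k$. Then $L$ extends over the open stratum $E_\cS^\circ$. No further divisor from $\cZ$ meets $E_\cS$, so $L$ has nontrivial monodromy around every boundary divisor of $E_\cS$. Thus $H_c^{n-k}(E_\cS^\circ,L)=H^{n-k}(E_\cS^\circ,L)$, and this space is dual to $H^{n-k}(E_\cS^\circ,L^\vee)$.

\begin{lemma}\label{lm:pairing}
There is a constant $c\neq0$ such that, for all $v\in H^n(U,L^\vee)$,
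\begin{equation}\label{eq:pairing}
\langle\bar u_y,v\rangle=c\sum_{\substack{\cS\subset\cZ\text{ nested}\\|\cS|=k}}\frac{\langle\Res_\cS\omega,\Res_\cS v\rangle}{\prod_{X\in\cS}m_X}.
\end{equation}
\end{lemma}
\begin{proof}
Consider first a punctured disc and a rank one system with monodromy $T\in\C[[\eps]]$, $T\ne1$. The canonical map of perverse sheaves $j_!\to Rj_*$ is the identity on nearby cycles and $1-T$ on vanishing cycles. It is an isomorphism if $T\not\equiv1$ modulo $\eps$.

There is also a map $\sigma:Rj_*\to j_!$, equal to $1-T$ on nearby cycles and to the identity on vanishing cycles. Both composites are $1-T$. If $T=e^{-2\pi i\eps m}$, then $1-T=2\pi im\eps+O(\eps^2)$. In this case $\sigma$ reduces modulo $\eps$ to the residue map onto the skyscraper sheaf at the origin, followed by the dual of the residue map for the dual system, up to a universal constant.

Near a point of $Y$, the canonical map $\mathrm{can}:j_!L_\eps[n]\to Rj_*L_\eps[n]$ is an exterior tensor product of such one-variable maps. Suppose the point lies on $E_X$ exactly for $X\in J$ among the $X\in\cZ$. Then $\eps^k\mathrm{can}^{-1}$ is a morphism near this point. Up to the factors that are isomorphisms, it equals
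$$\eps^{k-|J|}\,(1+O(\eps))\bigotimes_{X\in J}\frac{\sigma_X}{2\pi i\,m_X}.$$
These local morphisms are unique because $\mathrm{can}$ is injective. So they glue.

Modulo $\eps$, the glued morphism vanishes where $|J|<k$. Near $E_\cS$ with $|\cS|=k$ it is $\prod_{X\in\cS} m_X^{-1}$ times the composite of $\Res_\cS$ with the dual of $\Res_\cS$, up to a constant depending only on $n$ and $k$. A change of the ordering of $\cS$ changes both maps by the same sign. Morphisms of perverse sheaves are determined locally, so the glued morphism is the sum of these composites. Now apply it to $[\omega]$ and pair with $v$.
\end{proof}

\begin{lemma}\label{lm:nonzero}
We have $\gamma\neq0$. Hence $\bar u_x\ne0$ for every admissible $x$.
\end{lemma}
\begin{proof}
Let $v_0\in H^n(U,L^\vee)$ be the complex conjugate of $[\omega]$. Each $\Res_\cS\omega$ is a holomorphic $L$-valued form of top degree on $E^\circ_\cS$. It is square integrable, because $e_E(y)>0$ for all boundary divisors $E$ of $E_\cS$. So $\langle\Res_\cS\omega,\Res_\cS v_0\rangle$ is the square of its $L^2$-norm, times a nonzero constant independent of $\cS$. By \eqref{eq:res} and \eqref{eq:pairing}, we get $\langle\bar u_y,v_0\rangle\neq0$.

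The line bundle $\cO(-\Delta^--D)$, with the dual connection, has residues in $[0,1)$. It is the canonical extension of $L^\vee$, so its logarithmic de Rham complex defines the Hodge filtration $\mathsf F$ on $H^n(U,L^\vee)$. The iterated residue
$$H^n(U,L^\vee)\longrightarrow\bigoplus_\cS H^{n-k}(E^\circ_\cS,L^\vee)(-k)$$
is a morphism of mixed Hodge structures, hence strict for $\mathsf F$; see \cite{De71}, and \cite{Ti87} for unitary coefficients. The whole target lies in $\mathsf F^k$. So there is $v\in\mathsf F^kH^n(U,L^\vee)$ with the same residues as $v_0$. By \eqref{eq:pairing}, $\langle\bar u_y,v\rangle=\langle\bar u_y,v_0\rangle\ne0$.

The pairing is induced by the wedge product of the two logarithmic complexes, and there are no holomorphic forms of degree $n+1$. So $\mathsf F^{n-k+1}$ is orthogonal to $\mathsf F^k$. Therefore $\bar u_y\notin\mathsf F^{n-k+1}$, which says that $\gamma\neq0$. The last claim follows from Lemma \ref{lm:transport}.
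\end{proof}

\subsection{The Main Theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $k=\codim F\ge1$. Take $x_H=\alpha a_H-\nu_H$ and a non-real $x_*$. This weight is admissible. Set $\hbar=1$ and work over $\C[[\eps]]$. With $s=-\alpha+\eps$ and $g=\prod\ell_H^{\nu_H}$ we have
$$\Phi_xf^\eps=g\,\ell_*^{-x_*}f^s.$$

For any divisor $\Delta$ supported on $D$, let $H(\Delta)$ be the $n$-th hypercohomology of $\Omega^\bullet(\log D)(\Delta)$ with differential $\nabla_x+\eps\theta\wedge$. As in Lemma \ref{lm:order}, removing one component $E$ from $\Delta$ gives a quotient complex whose hypercohomology is killed by the residue along $E$. That residue is a unit of $\C[[\eps]]$ for $E_*$ and $E_\infty$, and it is nonzero for $E_X$. This has two consequences.
\begin{enumerate}
\item[(i)] Changing $\Delta$ along $E_*$ and $E_\infty$ does not change $H(\Delta)$.
\item[(ii)] The free module $H_x^+$ embeds into $H(\Delta)$ for every $\Delta\ge\Delta^+$.
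\end{enumerate}

Put $B(s)=b_f(s)b_f(s+1)\cdots b_f(s+N-1)$. Iterating the functional equation gives $B(s)f^s=Q_N(s)f^{s+N}$ for a differential operator $Q_N$. Integrate by parts. Modulo exact forms,
$$B(s)\,g\,\ell_*^{-x_*}f^s\,dz\ \equiv\ h(z,s)\,\ell_*^{-x_*-M}f^{s+N}dz$$
for some polynomial $h$ and some integer $M$. So in $H(\Delta)$, for large $\Delta$, the class $B(s)[\omega]$ is represented by the form $h\,\ell_*^{-M}g^{-1}f^Ndz$.

The order of this form along each $E_X$ tends to infinity with $N$, whatever $h$ and $M$ are. For large $N$ it is therefore a section of $\Omega^n(\log D)(\Delta^-)$, apart from poles along $E_*$ and $E_\infty$. By (i) and (ii),
$$B(-\alpha+\eps)\,[\omega]\in\iota(H_x^-).$$

The roots of $b_f$ are negative and $\alpha\le1$. So $B(-\alpha+\eps)$ is a unit times $\eps^{\mu_f(\alpha)}$. If $\mu_f(\alpha)<k$, then $u_x$ is divisible by $\eps$, and so $\bar u_x=0$. This contradicts Lemma \ref{lm:nonzero}.
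\end{proof}

\section{Example: Reflection Groups}

\subsection{An Upper Bound}
The next lemma holds for every arrangement. It is the argument of Kashiwara and Lichtin \cite{Ka76,Li89}, with the multiplicities retained.

\begin{lemma}\label{lm:upper}
For $0<\alpha\le1$, the multiplicity $\mu_f(\alpha)$ is at most the largest size of a nested set all of whose members satisfy $\alpha m_X\in\Z$ and $\alpha m_X\ge r_X$.
\end{lemma}
\begin{proof}
Let $\pi:Y_0\to\C^n$ be the part of $Y$ over $\C^n$. We use right $\mathcal D$-modules, and write $T$ for the substitution $s\mapsto s+1$. Let $\mathcal M$ be the $\mathcal D[s]$-module generated by $f^sdz$, and $\mathcal N$ the $\mathcal D_{Y_0}[s]$-module generated by its pullback.

Near a point of $Y_0$, let $\cS$ be the nested set of those $X$ for which $E_X$ contains the point. In suitable local coordinates the pullback is a unit times $\prod_{X\in\cS}t_X^{m_Xs+r_X-1}dt$. Differentiating the monomial shows that $\beta(s)\mathcal N\subset T\mathcal N$, where
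$$\beta(s)=\lcm_{\cS\text{ nested}}\ \prod_{X\in\cS}\ \prod_{j=0}^{m_X-1}(m_Xs+r_X+j).$$

Let $\mathcal H$ be the image of the direct image $\mathcal H^0\pi_+\mathcal N$ in $\C[z,f^{-1},s]f^sdz$ under restriction to $\{f\neq0\}$. It is coherent over $\mathcal D[s]$ and contains $f^sdz$. So $\mathcal M\subset\mathcal H\subset T^{-N}\mathcal M$ for some $N$.

On $\mathcal N$, multiplication by $\beta(s)$ factors through the injective map $T$. By functoriality, $\beta(s)\mathcal H\subset T\mathcal H$. Hence
$$\beta(s+N)\cdots\beta(s+1)\beta(s)\,\mathcal M\subset T^{N+1}\mathcal H\subset T\mathcal M.$$
Thus $b_f$ divides this product. Only the factor $\beta(s)$ can vanish at $-\alpha$, and its order there is at most the stated bound.
\end{proof}

\subsection{Calculating the Bernstein--Sato Polynomial}
Let $\A$ be the arrangement of a finite unitary reflection group, and let all $a_H=1$. We call a normal vector of a hyperplane a root. For a dense flat $X$, the reflections in the hyperplanes of $X$ permute $X$. They act irreducibly on the span of its roots, since otherwise $X$ would split into two orthogonal parts.

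\begin{lemma}\label{lm:round}
Let $X$ be a dense flat of a reflection arrangement.
\begin{enumerate}
\item[a)] Every flat $X'\subset X$ satisfies $|X'|\le(m_X/r_X)\,r(X')$.
\item[b)] $X$ is not the union of two proper subflats. Hence its contraction by any proper subflat is connected.
\end{enumerate}
\end{lemma}
\begin{proof}
a) By Schur's lemma, the orthogonal projections onto the root lines of $X$ add up to $m_X/r_X$ times the identity of their span. Multiply by the orthogonal projection onto the span of the roots of $X'$ and take the trace.

b) Suppose $X=X_1\cup X_2$ with proper subflats. Let $V_1$ and $V_2$ be spanned by the roots of $X_1\setminus X_2$ and of $X_2\setminus X_1$. Both are nonzero.

Let $\beta_1,\beta_2$ be roots of these two kinds. A reflection along $\beta_1$ sends $\beta_2$ to a root $\beta_2+c\beta_1$. If $c\neq0$, this root belongs neither to $X_1$ nor to $X_2$. So $c=0$, and $V_1\perp V_2$.

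Now $V_1$ is stable under the reflections from $X_1\cap X_2$ and from $X_1\setminus X_2$, and it is fixed by the remaining ones. This contradicts irreducibility.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reflection}]
Call a dense flat \emph{$\alpha$-critical} if $\alpha m_X\in\Z$ and $r_X\le\alpha m_X\le2m_X-r_X$. We claim that
\begin{equation}\label{eq:nested}
\mu_f(\alpha)=\max\{|\cS|:\ \cS\text{ is a nested set of $\alpha$-critical flats}\}.
\end{equation}

Reflection arrangements are free \cite{Te80}, and free arrangements satisfy $b_f(s)=\pm b_f(-s-2)$ by \cite{NM15}. So both sides of \eqref{eq:nested} vanish outside $0<\alpha<2$ and are invariant under $\alpha\mapsto2-\alpha$. We may assume $0<\alpha\le1$. Lemma \ref{lm:upper} then gives the inequality ``$\le$''.

Conversely, let $\cS$ be a nested set of $\alpha$-critical flats. For $X\in\cS$, let $X'$ be the union of the members of $\cS$ properly contained in $X$. This is a proper subflat of $X$. The number
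$$d_X=\alpha\,|X\setminus X'|-\big(r_X-r(X')\big)$$
is an integer. It is nonnegative, because Lemma \ref{lm:round}a) gives
$$\alpha\,|X\setminus X'|\ \ge\ \alpha\,\frac{m_X}{r_X}\big(r_X-r(X')\big)\ \ge\ r_X-r(X').$$
The sets $X\setminus X'$ are disjoint. Choose $\nu\in\N_0^\A$ with $\nu(X\setminus X')=d_X$ for all $X\in\cS$. Then $x=\alpha a-\nu$ satisfies $x(X)=r_X$ for all $X\in\cS$.

Let $F$ be the face of $P$ defined by the equations $y(X)=r_X$, $X\in\cS$. It is the product of the base polytopes of the contractions $X/X'$ with the independence polytope of the contraction of $\A$ by $\bigcup\cS$. These matroids have no loops, so $F$ is positive. The $X/X'$ are connected by Lemma \ref{lm:round}b), so each base polytope has codimension one. Hence $\codim F=|\cS|$ and $x\in\aff F$. The Main Theorem gives $\mu_f(\alpha)\ge|\cS|$, which proves \eqref{eq:nested}.

The right side of \eqref{eq:nested} is additive over irreducible factors. For irreducible $W$, the flat $\A$ can be added to any nested set, and a nested set not containing $\A$ lies in a proper flat. The proper flats are the arrangements of the proper parabolic subgroups. This gives the recursion. For $\mathbb S_n$ we have $r=n-1$, $m=\binom n2$ and $2m-r=(n-1)^2$.
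\end{proof}

\begin{example}
Formula \eqref{eq:BW} gives $b_3=(s+\frac23)(s+1)^2(s+\frac43)$ and
$$b_4=(s+\tfrac12)(s+\tfrac23)^2(s+\tfrac56)(s+1)^3(s+\tfrac76)(s+\tfrac43)^2(s+\tfrac32).$$
The double root $-\frac23$ comes from the nested set $\{1,2,3\}\subset\{1,2,3,4\}$.
\end{example}

\subsection{The Denominator of the Quantum Symmetrizer}
Now let $(W,S)$ be a finite Coxeter system with $m$ positive roots. Its quantum symmetrizer is
$$\Sym_W=\sum_{w\in W}q^{\ell(w)}w\ \in\ \Z[q]W.$$
It is invertible over $\mathbb Q(q)$. Define $D_W\in\Z[q]$ to be multiplicative over irreducible factors, and for irreducible $W$ by
$$D_W=(1-q^{2m})\cdot\lcm_{I\subsetneq S}D_{W_I}.$$

\begin{theorem}\label{thm:zagier}
The least common denominator of the coefficients of $\Sym_W^{-1}$ is $D_W$.
\end{theorem}
\begin{proof}
\emph{$D_W$ is a denominator.} This part follows \cite{BS94,MS96}. The symmetrizer is multiplicative over irreducible factors, so let $W$ be irreducible. The element $\Sym_W\Sym_{W_I}^{-1}$ is the sum of $q^{\ell(w)}w$ over all $w$ without a right descent in $I$. By inclusion and exclusion, $\sum_I(-1)^{|I|}\Sym_W\Sym_{W_I}^{-1}=q^mw_0$. Equivalently,
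$$\Sym_W^{-1}\big(q^mw_0-(-1)^{|S|}\big)=\sum_{I\subsetneq S}(-1)^{|I|}\Sym_{W_I}^{-1}.$$
Multiply on the right by $q^mw_0+(-1)^{|S|}$ and use induction.

\emph{The symmetrizer formula.} Let $C$ be the fundamental chamber, $f$ the product of the positive roots, and $\varphi$ a test function. Put
$$\mathrm{Sel}_v(s)=\int_{vC}|f|^s\varphi\,dz.$$
Let $G_w(s)$ be the value on $\varphi$ of the boundary value of $\prod_{\beta>0}(w\beta)(z)^s$ from the tube $\mathrm{Im}\,z\in wC$. This holomorphic function has moderate growth, locally uniformly in $s$. So $G_w$ is entire, by \cite[Theorem 3.1.15]{Ho83}.

Exactly $\ell(w^{-1}v)$ of the roots $w\beta$ are negative on $vC$. Decomposing real space into chambers for $\mathrm{Re}\,s>0$ gives
$$G_w(s)=\sum_{v\in W}q^{\ell(w^{-1}v)}\,\mathrm{Sel}_v(s),\qquad q=e^{\pi is}.$$
This is the analogue for $W$ of the formula in \cite{Le17}. It shows that the pole order of $\mathrm{Sel}_1$ at $s_0$ is at most the pole order of $\Sym_W^{-1}$ at $q_0=e^{\pi is_0}$.

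\emph{No factor can be dropped.} Let $q_0$ be a zero of $D_W$ of order $k$. Write $m_J$ for the number of positive roots supported in $J\subset S$. By the recursion, there is a family $\cS$ of $k$ connected subsets of the Coxeter diagram with $q_0^{2m_I}=1$ for all $I\in\cS$, such that any two are comparable or else disjoint and non-adjacent.

For each $I\in\cS$ pick a positive root $\beta_I$ with support $I$. Choose exponents $c_\beta\in s_0+\Z$, first with $c_\beta\ge0$ for all other positive roots. Then choose the $c_{\beta_I}$, by induction on $|I|$, so that
$$e_J:=|J|+\sum_{\supp\beta\subset J}c_\beta$$
vanishes for all $J\in\cS$. This is possible because $s_0m_I\in\Z$.

For arbitrary $J$, let $I_1,\ldots,I_p$ be the maximal members of $\cS$ inside $J$. Then $e_J\ge|J|-\sum|I_i|\ge0$. Moreover $e_J=0$ if $J$ is a union of members of $\cS$.

Lower $s_0$ by an even integer so that all $c_\beta-s_0\ge0$. Take $\varphi=\varphi_0\prod\beta^{c_\beta-s_0}$, where $\varphi_0\ge0$ is a cutoff function equal to $1$ near $0$. For $s=s_0+\eps$, the integrand on $C$ is $\varphi_0\prod\beta^{c_\beta+\eps}$.

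Divide $C$ into sectors according to the ordering of the values of the simple roots. In a sector, let $J_i$ be the set of the $i$ smallest ones. A positive root is comparable to the largest simple root in its support. Substituting ratios of consecutive coordinates shows that, for small $\eps>0$, the integral over the sector lies between two positive constant multiples of
$$\prod_i\frac1{e_{J_i}+\eps\,m_{J_i}}.$$
In particular, all these integrals converge for $\mathrm{Re}\,\eps>0$.

List $\cS$ in order of increasing size. The $k$ partial unions are distinct, so they all occur among the $J_i$ of some sector. Hence $\mathrm{Sel}_1(s_0+\eps)\ge\mathrm{const}\cdot\eps^{-k}$, and $\Sym_W^{-1}$ has a pole of order at least $k$ at $q_0$.
\end{proof}

\begin{example}
For $\mathbb S_n$ we get $D_1=1$ and $D_n=(1-q^{n(n-1)})\lcm_{i+j=n,\ i,j\geq1}(D_iD_j)$. Zagier's conjectured denominator is $\delta_n=\prod_{k=2}^n(1-q^{k(k-1)})$. The recursion gives $D_n=\delta_n$ for $n\le7$ and $D_8=(1-q^2+q^4)\,\delta_8$. The extra factor persists for all larger $n$. So his conjecture holds exactly for $n\le7$.
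\end{example}

\section{Application to the Monodromy Conjecture}

\subsection{The Zeta Function as a Sum over Faces}
We return to an arbitrary arrangement with multiplicities $a$. Let $\Lef$ be the class of the affine line, and let $Z_f(T)$ be the motivic integral of $T^{\ord f}$ over the arcs of $\C^n$. The following formula is essentially that of Kutler and Usatine \cite{KU23}; we include the short proof.

For $v\in\N_0^\A$, let $h(v)$ be the largest $v$-weight of a basis of the matroid. This is the maximum of $\langle v,\cdot\rangle$ on $P$. It is linear on each normal cone, and $h(1_X)=r_X$.

\begin{lemma}\label{lm:zeta}
There are polynomials $\chi_F(\Lef)$, divisible by $(\Lef-1)^{\codim F}$, such that
$$Z_f(T)=\Lef^{-n}\sum_{F\text{ positive}}\chi_F(\Lef)\sum_{v\in\tau_F^\circ\cap\Z^\A}\Lef^{-h(v)}\,T^{\langle a,v\rangle},$$
where $\tau_F^\circ$ is the relative interior of $\tau_F$.
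\end{lemma}
\begin{proof}
Fix $v$ and consider the arcs with $\ord\ell_H=v_H$ for all $H$. Use a basis $B$ of maximal weight as coordinates, and write $\ell_H=t^{v_H}u_H(t)$ for $H\in B$.

By maximality, any $\ell_{H'}$ involves only those $H\in B$ with $v_H\ge v_{H'}$. Let $\ell^v_{H'}$ be the part of $\ell_{H'}$ with $v_H=v_{H'}$. The conditions on the arc say precisely that no $\ell_{H'}^v$ vanishes at $u(0)$.

The forms $\ell^v_{H'}$ realize the matroid $M_v$ whose bases are the bases of maximal weight. So our set of arcs has measure $\Lef^{-n-h(v)}\chi_{M_v}(\Lef)$, with $\chi_{M_v}$ the characteristic polynomial.

The matroid $M_v$ depends only on the face $F$ on which $v$ is maximal. Its characteristic polynomial vanishes if it has a loop. Otherwise $F$ is positive. In that case $M_v$ has at least $\dim\tau_F=\codim F$ connected components, since every element of $\tau_F$ is constant on its base polytope. Each component contributes a factor $\Lef-1$.
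\end{proof}

\subsection{The Orders of the Poles}
\begin{theorem}\label{thm:motivic}
For every $\alpha$, the series $Z_f(T)$ is a finite sum of terms
$$\frac{p(\Lef^{\pm1},T)}{\prod_{X\in\mathcal T}(1-\Lef^{-r_X}T^{m_X})},$$
where $p$ is a polynomial divisible by $(\Lef-1)^{|\mathcal T|}$, and $\mathcal T$ is a set of dense flats of which at most $\mu_f(\alpha)$ satisfy $r_X/m_X=\alpha$.
\end{theorem}
\begin{proof}
All ratios $r_X/m_X$ lie in $(0,1]$, so we may assume $0<\alpha\le1$. Fix a positive face $F$. The rays of $\tau_F$ are spanned by vectors $1_X$. Call a ray \emph{special} if $r_X=\alpha m_X$.

Order the rays so that the special ones come last, and form the pulling triangulation of $\tau_F$. Each of its maximal cones arises from a complete flag of faces $\tau_F=\tau_0\supset\tau_1\supset\cdots$, and is spanned by the first rays of the $\tau_i$.

Suppose such a cone has a special ray, and let $i$ be minimal such that the first ray of $\tau_i$ is special. Then all rays of $\tau_i$ are special, and the cone has exactly $\dim\tau_i$ special rays.

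Now $\tau_i=\tau_{F'}$ for a face $F'\supset F$, which is again positive. The equations $y(X)=r_X$ for the rays of $\tau_i$ define $\aff F'$. As these rays are special, $\alpha a\in\aff F'$. The Main Theorem with $\nu=0$ gives
$$\dim\tau_i=\codim F'\le\mu_f(\alpha).$$
So no cone of the triangulation has more than $\mu_f(\alpha)$ special rays.

Finally, $\tau_F^\circ$ is a disjoint union of relatively open cones of the triangulation. The sum over the lattice points of such a cone is a polynomial divided by $\prod(1-\Lef^{-r_X}T^{m_X})$, with the product taken over its rays. Insert this into Lemma \ref{lm:zeta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeta}]
In the formula for $Z_f$ coming from the wonderful model, the classes of all strata are polynomials in $\Lef$. So $Z_f^{\rm top}(s)$ is the limit of $Z_f(\Lef^{-s})$ for $\Lef\to1$, as in \cite{DL98}. Each term in Theorem \ref{thm:motivic} tends to a constant multiple of
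$$\prod_{X\in\mathcal T}\frac1{m_Xs+r_X}.$$
Hence the pole of $Z_f^{\rm top}$ at $-\alpha$ has order at most $\mu_f(\alpha)$, for every $\alpha$.
\end{proof}

For a general arrangement, the Main Theorem gives only a lower bound, and only for roots in $[-1,0)$. Its equality with the bound of Lemma \ref{lm:upper} in Section 4 rests on Lemma \ref{lm:round}. This leaves the following question.

\begin{problemX}
Are the multiplicities of the roots of $b_f$ determined by the matroid for every reduced free arrangement?
\end{problemX}

\end{document}
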